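\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\sk}{\operatorname{sk}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Tor}{\operatorname{Tor}}

\title{\bf A polynomial rank bound\\ for free actions on products of spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We describe the mod $p$ cochains of the Borel construction on a product of $k$ spheres by means of a filtered $E_\infty$-algebra of coefficients. From this description we deduce that a free action of $(\Z/p)^r$ forces $r\le 2k^3$ for $p\ge5$ and $r\le 2k^4$ for $p=3$, whatever the dimensions of the spheres. The previous bound in terms of $k$ alone was exponential.
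\end{abstract}

\section{Introduction}

The problem behind this paper is to bound the rank $r$ of a group $(\Z/p)^r$ acting freely on a product of $k$ spheres. The rank conjecture predicts $r\le k$. At the prime $2$ this is now a theorem (\cite{Va}). At odd primes it is known only under restrictions on the number or the dimensions of the spheres, and the best general estimate that we have found in the literature is $r\le 2^k-1$.

We prove that the growth is at most polynomial, uniformly in the prime and in the dimensions:
\[
r\le 2k^3\quad (p\ge5),\qquad\qquad r\le 2k^4\quad(p=3).
\]
The spheres may have any parities, and the group may act nontrivially on cohomology. Only the mod $p$ cohomology ring of the space is used. For an action which is not free, the same numbers bound the corank of a largest isotropy group (Theorem \ref{main}). We do not obtain the conjectured bound $r\le k$.

The guiding example is that of torus actions in rational homotopy theory (\cite{Hal}), which Hanke adapted to large primes (\cite{Han}). There one writes down a model of the Borel construction, regards the coefficients of its differential as equations, and counts them. Modulo $p$ a model has infinitely many generators, because of the Dyer--Lashof operations. We deal with this by giving each spherical class a fractional weight slightly smaller than its degree. The only coefficients which matter turn out to be those whose degree exceeds their weight, and there are polynomially many of them. They need not be cocycles, so we cannot simply set them equal to zero. We use cones of self-maps instead, constructed by the vanishing line argument of Hopkins and Smith (\cite{HS}).

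The paper is arranged as follows. Section 2 recalls the conjecture and what is known about it. Section 3 collects the facts we need on filtered algebras and on free algebras. In Section 4 we construct the algebra of coefficients of a Borel construction. In Section 5 we construct the self-maps and deduce the bound.

\section{The rank conjecture}

This section gives the background. Of the results quoted here, only Theorem \ref{quillen} enters the proof of Theorem \ref{main}.

\begin{conjecture}\label{conj}
If $(\Z/p)^r$ acts freely on a finite complex $X\simeq S^{n_1}\times\dots\times S^{n_k}$, then $r\le k$.
\end{conjecture}

The case $k=1$ is due to P.~A.~Smith and the case $k=2$ to Heller (\cite{He}). For spheres of equal dimension the conjecture was proved by Carlsson (\cite{Ca}) for homologically trivial actions, and by Adem and Browder (\cite{AB}) for all actions when $p$ is odd. Hanke (\cite{Han}) proved it for $p>3\dim X$. Okutan and Yal\c c\i n (\cite{OY}) proved it when the average of the $n_i$ is large compared with their differences.

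Without such hypotheses one relies on lower bounds for the homology of an arbitrary free complex. Carlsson conjectured that its total mod $p$ Betti number is at least $2^r$, which would give Conjecture \ref{conj}. VandeBogert (\cite{Va}) has proved this for $p=2$. For odd $p$ the corresponding statement about chain complexes is false (\cite{IW}), and one has the following linear bound.

\begin{theorem}[\cite{ABIM}]
Let $C$ be a finite complex of finitely generated free $\F_p[(\Z/p)^r]$-modules with nonzero homology. Then the Loewy lengths of its homology modules add up to at least $r+1$.
\end{theorem}

For a product of $k$ spheres this gives the estimate $r\le 2^k-1$ mentioned above. To improve on it we shall use the multiplication of cochains. The link with isotropy groups is the usual one.

\begin{theorem}[\cite{Qu}, Thm.~7.7]\label{quillen}
Let $E$ be an elementary abelian $p$-group and $X$ a finite-dimensional $E$-CW complex with $H^*(X;\F_p)$ finite-dimensional and nonzero. The Poincar\'e series of $H^*_E(X;\F_p)$ is rational, and the order $\rho$ of its pole at $1$ is the largest rank of an isotropy group. In particular
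$\sum_{i\le n}\dim H^i_E(X;\F_p)=O(n^\rho)$.
\end{theorem}

\section{Filtered algebras and Dyer--Lashof operations}

From now on $p$ is odd and $\F=\F_p$. A \emph{complex} is an object of the derived $\infty$-category of $\F$. Degrees are cohomological, so $[-1]$ raises them by one. We write $Y/Y'$ for the cofibre of a map $Y'\to Y$. An \emph{algebra} is an $E_\infty$-algebra over $\F$, and $\Sym$ is the free algebra functor. General references are \cite{Lu} and, for filtered algebras and cell attachments, \cite{GKR}.

\emph{Weights} are the elements of $\frac1D\Z$, for a fixed positive integer $D$. A \emph{filtered complex} $M$ is a diagram $w\mapsto M_w$ on the ordered set of weights, with $M_w=0$ for $w\ll0$. We write $M_{<w}=M_{w-1/D}$. The functors $|M|=\operatorname{colim}M_w$ and $\gr M=(M_w/M_{<w})_w$ are symmetric monoidal and preserve colimits. We denote by $M\langle i,w\rangle$ the shift of $M$ which raises degrees by $i$ and weights by $w$. A complex $S$ \emph{placed in weight $m$} is the filtered complex which is zero below $m$ and constant with value $S$ from $m$ on.

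\begin{definition}
The \emph{excess} of a class of degree $i$ and weight $w$ is $i-w$. A filtered or weight-graded complex $M$ \emph{has excess $\le c$} if $H^i(M_w)=0$ whenever $i-w>c$. It is \emph{bounded} if this holds for some $c$.
\end{definition}

Bounds on the excess add under tensor products. They are preserved by extensions and by colimits, in particular by homotopy orbits.

A filtered or graded algebra $R$ is \emph{connected} if it vanishes in negative weights and $R_0=\F$. Given $m>0$ and a map $S[-1]\to R_m$, we \emph{attach the cell $S$ in weight $m$} by forming
\[
R\cup S=R\otimes_{\Sym(S[-1])}\F ,
\]
with $S$ placed in weight $m$. This algebra has a second, exhaustive and multiplicative filtration, by the \emph{length} $l\ge0$ of words in $S$. Its associated graded is $R\otimes\Sym(S)$. In particular $R\to R\cup S$ is an equivalence in weights $<m$, and has cofibre $S$ in weight $m$.

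Every connected $R$ has \emph{skeleta} $R^{(m)}\to R$. They are defined by $R^{(0)}=\F$ and
\[
R^{(m)}=R^{(<m)}\cup S_m,\qquad S_m=R_m/R^{(<m)}_m ,
\]
where $R^{(<m)}$ is the preceding skeleton. The map $R^{(m)}\to R$ is an equivalence in weights $\le m$.

Let $\mathcal Q$ denote the derived indecomposables of connected graded algebras (\cite{Ba}, \cite{GKR}). This functor is left adjoint to the trivial square-zero extension, and $\mathcal Q(\Sym S)=S$. Hence attaching $S$ to $R$ in weight $m$ changes $\mathcal Q(\gr R)$ only in weight $m$, by a map with cofibre $S$. It follows that
\begin{equation}\label{cells}
S_m\simeq \mathcal Q(\gr R)_m .
\end{equation}

There is a similar construction for an $R$-module $P$ vanishing in negative weights. If $\sk_{<u}P\to P$ is an equivalence in weights $<u$, we attach a free module on $P_u/(\sk_{<u}P)_u$, placed in weight $u$, to obtain $\sk_uP$. This commutes with base change along maps of connected algebras. If $R$ is augmented and $\bar P=\F\otimes_RP$, we therefore have
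\begin{equation}\label{modcells}
P_u/(\sk_{<u}P)_u\simeq\gr_u\bar P,\qquad |\F\otimes_R\sk_uP|\simeq\bar P_u .
\end{equation}
A module is \emph{finite} if it is a finite iterated extension of modules $R\langle i,w\rangle$.

The cohomology of free algebras is classical. We state it with lower indices.

\begin{theorem}[\cite{BMMS}, IX.2.1]\label{free}
Let $x$ be a class of any integer degree. Then $H^*(\Sym(\F x))$ is the free graded commutative algebra on $x$ and the classes
\[
\beta^{\epsilon_1}Q_{i_1}\cdots\beta^{\epsilon_m}Q_{i_m}x,\qquad
m\ge1,\quad \epsilon_j\in\{0,1\},\quad 1\le i_1,\quad i_j\le i_{j+1}-\epsilon_{j+1},
\]
where each $i_j$ has the parity of the degree of the class to which $Q_{i_j}$ is applied. The operation $\beta^\epsilon Q_i$ multiplies the length by $p$ and sends degree $d$ to degree $pd-i(p-1)+\epsilon$.
\end{theorem}

If $x$ is placed in a positive weight, $\beta^\epsilon Q_i$ acts on the excess by
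\begin{equation}\label{excess}
e\longmapsto pe-i(p-1)+\epsilon .
\end{equation}
We call a class \emph{positive} if its excess is positive. If only finitely many of the generators in Theorem \ref{free} are positive, we let $\nu(x)$ be the number of positive generators of even degree. Otherwise we put $\nu(x)=\infty$.

\begin{lemma}\label{positive}
Let $x$ have excess $e$.
\begin{enumerate}
\item[(i)] If $e\le0$, no generator is positive.
\item[(ii)] If $x$ is odd and $e<1$, then $\nu(x)=\#\{m\ge1: p^m(1-e)<2\}$. If moreover $e\le1-2/p$, no generator other than $x$ is positive.
\item[(iii)] If $x$ is even and $e\le1$, no generator other than $x$ is positive.
\item[(iv)] If $x$ is even and $1<e<2-2/p$, then $\nu(x)=1+\nu(x')$, where $x'$ is an odd class of excess $pe-2p+3$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{excess}, an operation with $i\ge1$ never turns a non-positive class into a positive one. This gives (i).

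In (ii), an innermost index $\ge3$ gives excess less than $p-3(p-1)+1<0$. If the innermost index is $1$, the inequalities of Theorem \ref{free} leave only the odd classes $Q_1^mx$ and the even classes $\beta Q_1^mx$. Their excesses are $1-p^m(1-e)$ and $2-p^m(1-e)$.

In (iii), the innermost operation gives excess at most $p-2(p-1)+1\le0$.

In (iv), the only innermost operation which can give a positive class is $\beta Q_2$. The class $x'=\beta Q_2x$ is odd, its excess is $pe-2p+3<1$, and it can be followed only by $Q_1^m$ or $\beta Q_1^m$.
\end{proof}

\section{Weights, coefficients and the Borel construction}

Let $X$ be a space with
\[
H^*(X;\F)=\Lambda=\bigotimes_{j=1}^k\F[y_j]/(y_j^2),\qquad \deg y_j=n_j\ge1 .
\]
Let $d_1<\dots<d_\ell$ be the distinct values of the $n_j$. Put $s=2$ if $p\ge5$ and $s=3$ if $p=3$, so that $1/s\le 1-2/p$. Define
\[
\delta(d_m)=\frac{1-(s+1)^{m-\ell-1}}{s},\qquad \sigma=(s+1)^{-\ell}.
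\]
The following properties are immediate:
\begin{equation}\label{delta}
\frac1{s+1}\le\delta(d_m)\le\frac{1-\sigma}s,\qquad
\delta(d_{m-1})-\delta(d_m)\ge\sigma,\qquad
(s+1)\,\delta(d_{m-1})=1+\delta(d_m).
\end{equation}

We give $y_j$ the weight $w_j=n_j-\delta_j$, where $\delta_j=\delta(n_j)$, and we take for $D$ a common denominator. For $I\subset\{1,\dots,k\}$, the degree, weight and excess of the monomial $y_I$ are denoted by $n_I$, $w_I$ and $\delta_I$. Thus $\Lambda$, with its strictly commutative product, becomes a connected graded algebra. We let $\Phi_w\subset H^*(X;\F)$ be the span of the monomials of weight $\le w$.

\begin{lemma}\label{fibre}
The cohomology of $\mathcal Q(\Lambda)$ has a basis consisting of
\begin{enumerate}
\item[(a)] the images of the generators $y_j$;
\item[(b)] for each $j$ with $n_j$ even, a class $v_j$ of degree $2n_j-1$ and weight $2w_j$;
\item[(c)] classes of excess $\le-1$.
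\end{enumerate}
\end{lemma}

\begin{proof}
Let $x$ be a positive class, either odd of excess $\le1-2/p$ or even of excess $\le1$. Let $\Lambda_x$ be the strict exterior, respectively polynomial, algebra on $x$. By Lemma \ref{positive}, $H^*(\Sym(\F x))=\Lambda_x\otimes K$, where $K$ is generated by non-positive classes of positive weight. These map to zero in $\Lambda_x$.

The cohomology of $\Gamma=\F\otimes_{\Sym(\F x)}\Lambda_x$ is therefore a subquotient of $\Tor^K(\F,\F)$. By the bar construction, $\Gamma$ has excess $\le-1$ in positive weights. By induction on the weight, the same holds for the skeleta of $\Gamma$ and their cells, hence for $\mathcal Q(\Gamma)=\mathcal Q(\Lambda_x)/\F x$.

Now $\mathcal Q(\Lambda)$ is the direct sum of the indecomposables of the $k$ factors. For $n_j$ odd the factor is $\Lambda_{y_j}$. For $n_j$ even it is the pushout $\F[y_j]\otimes_{\F[y_j^2]}\F$, and the above applies to both $y_j$ and $y_j^2$.
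\end{proof}

Suppose now that an elementary abelian $p$-group $E$ acts on $X$, trivially on the indecomposables of $H^*(X;\F)$. Put
\[
B=C^*(BE;\F),\qquad A=C^*(X_{hE};\F).
\]
The complexes of $\F E$-modules with finite-dimensional cohomology form the thick subcategory generated by $\F$. Hence $(-)^{hE}$ is an equivalence from them to perfect $B$-modules, with inverse $\F\otimes_B-$. In particular $A$ is perfect and $\F\otimes_BA\simeq C^*(X;\F)$.

Let $R$ be a connected filtered algebra with an algebra map $|R|\to B$. We augment $R$ by $|R|\to B\to\F$. The \emph{realization} of an $R$-module $M$ is
\[
\widehat M=B\otimes_{|R|}|M| .
\]
Realization is exact and symmetric monoidal, and it sends $R\langle i,w\rangle$ to $B[-i]$.

\begin{remark}\label{kill}
Let $m>0$. A map $S\to B/R_m$ is a map $S[-1]\to R_m$ together with a null-homotopy of its composite to $B$. It therefore determines $R'=R\cup S$ and an extension $|R'|\to B$. By construction the composite $S\to B/R_m\to B/R'_m$ is null.
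\end{remark}

Let $t$ be one of the classes $y_j$ or $v_j$, and suppose that $w_I$ is less than the weight $w(t)$ of $t$. We introduce a symbol $(t,I)$ of degree $\deg t+1-n_I$ and weight $w(t)-w_I$. It stands for the coefficient of $y_I$ in the differential of $t$.

\begin{theorem}\label{model}
There are a connected filtered algebra $R$, an algebra map $|R|\to B$ and a map of $R$-modules $R\to N$ with the following properties.
\begin{enumerate}
\item[(i)] $N/R$ is an iterated extension of the modules $R\langle n_I,w_I\rangle$, $I\neq\emptyset$.
\item[(ii)] $\widehat N\simeq A$ as a $B$-module.
\item[(iii)] $\mathcal Q(\gr R)$ is concentrated in finitely many weights. As a bigraded vector space, the positive part of its cohomology is a subquotient of the span of the symbols $(t,I)$, where the symbols $(y_j,\emptyset)$ with $n_j$ even are omitted.
\end{enumerate}
\end{theorem}

\begin{proof}
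By induction on $w$ we construct a map $R\to P$ of connected filtered algebras, compatible algebra maps $|R|\to B$ and $|P|\to A$, and an equivalence of graded algebras
\[
\gr\bar P\simeq\Lambda^{(w)},\qquad\text{where }\bar P=\F\otimes_RP .
\]
These data give a map $|\bar P|\to C^*(X;\F)$, on which we impose the following condition.
\begin{quote}
$(*)$ For $u\le w$, the map $H^*(\bar P_u)\to H^*(X;\F)$ is injective with image $\Phi_u$, and it induces the identity $\Lambda_u\to\Phi_u/\Phi_{<u}$.
\end{quote}

For $w=0$ take $R=P=\F$. Let $w>0$, and assume the construction made for the preceding weight. Put
\[
\Lambda'=\Lambda^{(<w)}_w,\qquad T=\Lambda_w/\Lambda'=\mathcal Q(\Lambda)_w,\qquad U=\sk_{<w}P ,
\]
and consider the cofibre sequence
\[
Z=\widehat U/U_w\longrightarrow Y=A/U_w\longrightarrow C=A/\widehat U .
\]
By \eqref{modcells} we have $P_w/U_w=\Lambda'$, so $P_w\to A$ induces a map $a:\Lambda'\to Y$ with cofibre $A/P_w$. Our aim is to extend $a$ to $\Lambda_w$ after enlarging $R$.

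\smallskip
\emph{Step 1: extending the map to $C$.}
By $(*)$ and \eqref{modcells}, the cohomology of $\F\otimes_BC$ is $H^*(X;\F)/\Phi_{<w}$. It lies in degrees $>w$. Let $d$ be the least integer greater than $w$. Since $C=(\F\otimes_BC)^{hE}$, we get
\begin{equation}\label{low}
H^i(C)=0\quad(i<d),\qquad H^d(C)=\bigl(H^d(X;\F)/\Phi_{<w}\bigr)^E .
\end{equation}

Let $K$ be the kernel of $H^*(\Lambda')\to\Lambda_w$, that is, the image of $H^*(T[-1])$. We claim that $K$ maps to zero in $H^*(C)$. In Lemma \ref{fibre}, the classes (a) come from $\Lambda_w$ and contribute nothing to $K$. The classes (c) contribute only in degrees $\le w$, where $H^*(C)$ vanishes. Each $v_j$ of weight $w$ contributes at most one dimension, in degree $2n_j=d$.

For these $j$ the squares $y_j^2\in H^*(\Lambda')$ lie in $K$. They are linearly independent, because $\Lambda^{(<w)}$ is also a skeleton of the algebra obtained from $\Lambda$ by omitting these relations $y_j^2=0$. So they span $K$ in degree $d$. By $(*)$, $y_j$ lifts to a class in $H^*(\bar P_{w_j})$ whose image in $H^*(X;\F)$ is $y_j$. The square of this image is zero, and \eqref{low} proves the claim.

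Suppose that $y_j$ has weight $w$. Then $n_j=d$. Decomposable monomials of degree $d$ have excess at least $2/(s+1)>\delta_j$, so they lie in $\Phi_{<w}$. Hence $E$ acts trivially on $H^d(X;\F)/\Phi_{<w}$, and $y_j$ defines a class in $H^d(C)$.

The generators of weight $w$ are independent modulo the image of $H^*(\Lambda')$. As we work over a field, we can thus extend $\Lambda'\to Y\to C$ to a map $b:\Lambda_w\to C$ sending each of them to its class. The resulting square determines a lift
\[
o:T[-1]\longrightarrow Z
\]
of the composite $T[-1]\to\Lambda'\to Y$.

\smallskip
\emph{Step 2: adjoining coefficients.}
The skeleta of $U$ give a finite filtration of $Z$ by the complexes $Z_u=\widehat{\sk_uP}/(\sk_uP)_w$, for $0\le u<w$. Its quotients are
\[
Z_u/Z_{<u}=\Lambda_u\otimes(B/R_{w-u}).
\]
Suppose that $o$ has been lifted to $Z_u$ with $u>0$. Its projection to $Z_u/Z_{<u}$ is adjoint to a map
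\[
T[-1]\otimes\Lambda_u^\vee\longrightarrow B/R_{w-u}.
\]
Attach the corresponding cell to $R$ as in Remark \ref{kill}, and replace $P$ by its base change. This leaves $\bar P$, $C$ and the modules $\widehat{\sk_uP}$ unchanged, and all the maps above are natural for base change. The projection of $o$ is now null, so $o$ lifts to $Z_{<u}$. After finitely many such steps, $o$ is lifted to $Z_0=B/R_w$.

Write $R^-,P^-,Y^-$ for the objects at this point. Attach the cell $S=T[-1]$ to $R^-$ in weight $w$, along $o$, and write $R^+,P^+,Y^+$ for the results of base change. Then $P^+_w/P^-_w=S$, and $Y^+$ is the cofibre of $T[-1]\to\Lambda'\to Y^-$. In other words,
\[
Y^+=Y^-\amalg_{\Lambda'}\Lambda_w .
\]
The canonical map $\Lambda_w\to Y^+$ extends $a$ and lifts $b$.

\smallskip
\emph{Step 3: the new cell of $P$.}
Dividing by $\Lambda'$, we obtain a map $T\to Y^+/\Lambda'=A/P_w^+$. This is a map $T[-1]\to P^+_w$ with a null-homotopy in $A$, and its projection to $\Lambda'$ is the attaching map of $\Lambda^{(w)}$. The description of $Y^+$ as a pushout also shows that
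\begin{equation}\label{tauto}
\text{the composite }\ T[-1]\to P_w^+\to P_w^+/P_w^-=S\ \text{ is the identity, up to sign.}
\end{equation}
We take $R=R^+$ and $P=P^+\cup T$. Then $|P|$ maps to $A$, and $\gr\bar P\simeq\Lambda^{(w)}$.

To check $(*)$, note that the map $\Lambda_w=\gr_w\bar P\to C^*(X;\F)/\bar P_{<w}$ is induced by $b$. It sends each generator of weight $w$ to its class, by the choice of $b$. It does the same for each decomposable monomial, by multiplicativity and $(*)$ in lower weights. So on cohomology it is the inclusion of $\Phi_w/\Phi_{<w}$. Comparing long exact sequences gives $(*)$ in weight $w$. This completes the induction.

Stop at a weight $W$ at least as large as all the $w_I$ and all the $2w_j$, and put $N=\sk_WP$. Then (i) follows from \eqref{modcells}. By $(*)$, the map of perfect modules $\widehat N\to A$ becomes an equivalence under $\F\otimes_B-$, which gives (ii).

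The cells attached to $R$ are the complexes $\mathcal Q(\Lambda)_w[-1]\otimes\Lambda_u^\vee$, in weight $w-u$, for $0\le u<w\le W$. In them, the classes (c) of Lemma \ref{fibre} give only non-positive classes. This proves (iii), except for the omitted symbols.

\smallskip
\emph{Step 4: even spheres.}
Let $n$ be even, let $V$ be the span of the generators of degree $n$, and let $w$ be their weight. A class of weight $w$ and degree $>n$ has excess $>1$. The only classes of excess $>1$ in the attached cells are the $(y_j,\emptyset)$. Indeed, $(v_j,I)$ has excess $2\delta_j-\delta_I<1$, and for $I\ne\emptyset$ the inequality $w_I<w_j$ forces $\delta_I>\delta_j$. It follows that $H^{n+1}(\mathcal Q(\gr R)_w)$ is a quotient of $V=H^{n+1}(S)$, where $S$ is the last cell attached at stage $w$. We must show that every linear form $\varphi$ on this quotient is zero.

The form $\varphi$ defines a map from $\gr R$ to the trivial square-zero extension $\mathbb D=\F\oplus\F\alpha$, where $\alpha$ has degree $n+1$ and weight $w$. The algebra $\mathbb D\otimes_{\gr R}\gr P$ has a multiplicative filtration with two quotients, $\Lambda^{(W)}$ and $\alpha\Lambda^{(W)}$. Its boundary map is a derivation
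\[
\theta:H^*(\Lambda^{(W)})\longrightarrow\alpha H^*(\Lambda^{(W)}).
\]
On the algebra $\gr R^-$ of stage $w$ the map to $\mathbb D$ is trivial, since $H^{n+1}(\mathcal Q(\gr R^-)_w)=0$. Hence the weight $w$ part of $\mathbb D\otimes_{\gr R}\gr P$ is the cofibre of a map $T[-1]\to\Lambda'\oplus\F\alpha$. By \eqref{tauto} the second component of this map is $\pm\varphi$. Thus $\theta(y_j)=\pm\varphi(y_j)\alpha$ for $y_j\in V$.

On the other hand $y_j^2=0$ in $H^*(\Lambda^{(W)})$, so
\[
0=\theta(y_j^2)=\pm2\,\varphi(y_j)\,\alpha y_j .
\]
As $p$ is odd, $\varphi=0$.
\end{proof}

\begin{corollary}\label{count}
Let $\nu$ be the sum of the numbers $\nu(x)$ over a homogeneous basis of $H^*(\mathcal Q(\gr R))$. Then
\[
\nu+\binom k2\le 2k^{s+1}.
\]
\end{corollary}

\begin{proof}
Lemma \ref{positive} gives the following two estimates for a class $x$ of excess $e$.

\begin{enumerate}
\item[(A)] If $e\le s/(s+1)$, or if $x$ is even and $e\le1$, then $\nu(x)\le1$.
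\item[(B)] If $e\le1-\sigma$, or if $x$ is even and $e=1+\delta_j$, then $\nu(x)\le(s-1)k$.
\end{enumerate}
For (A) it suffices to note that $p^2/(s+1)\ge2$. For (B), an odd class of excess $\le1-\sigma$ has
\[
\nu(x)\le\#\{m\ge1:p^m<2(s+1)^\ell\},
\]
which is at most $\ell$ if $p\ge5$ and at most $2\ell-1$ if $p=3$. For an even class of excess $1+\delta_j$, the class $x'$ of Lemma \ref{positive}(iv) has excess $3-p(1-\delta_j)$. If $p\ge5$ this is less than $1/2$, so $\nu(x)=1$. If $p=3$ it equals $3\delta_j\le1-\sigma$, so $\nu(x)\le2\ell$.

We now go through the positive symbols, using \eqref{delta}. In a symbol $(y_j,I)$ every $i\in I$ has $n_i<n_j$, and the excess is $1+\delta_j-\delta_I$.
\begin{itemize}
\item The symbols $(y_j,\emptyset)$ with $n_j$ odd and the symbols $(y_j,\{i\})$ satisfy (B). There are at most $\binom{k+1}2$ of them.
\item The symbols $(y_j,I)$ with $2\le|I|\le s$ have excess at most $1-\delta_j$, so they satisfy (A). There are at most $\sum_{a=3}^{s+1}\binom ka$ of them. Those with $|I|>s$ are non-positive, by the last relation in \eqref{delta}.
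\item The symbol $(v_j,\emptyset)$ is even, of excess $2\delta_j<1$. For $I\neq\emptyset$ the excess of $(v_j,I)$ is less than $2/s-|I|/(s+1)$. So these symbols satisfy (A), and they are non-positive for $|I|\ge3$. At most $k\bigl(1+k+\binom k2\bigr)$ of them are positive.
\end{itemize}
Adding up, $\nu+\binom k2$ is at most
\[
\tfrac76k^3+k^2+\tfrac56k\quad(s=2),\qquad\qquad
\tbinom k4+\tfrac53k^3+\tfrac32k^2+\tfrac56k\quad(s=3).
\]
For $k\ge2$ these numbers are at most $2k^{s+1}$. For $k=1$ the list consists either of $(y_1,\emptyset)$ or of the two symbols $(v_1,I)$, and $\nu\le2$ in both cases.
\end{proof}

\section{Self-maps and the polynomial rank bound}

We now remove the positive polynomial generators of $R$, at the cost of one cone each. A \emph{self-map of positive degree} of a module $M$ is a map $M\langle i,w\rangle\to M$ with $i>0$.

\begin{proposition}\label{selfmaps}
Let $R$ be a connected filtered algebra and $M$ a finite bounded $R$-module. Let $R'=R\cup S$, and suppose that the sum $c$ of the numbers $\nu(x)$ over a homogeneous basis of $H^*(S)$ is finite, and that only finitely many of the $x$ are positive. Then there is a finite bounded $R'$-module obtained from $R'\otimes_RM$ by taking $c$ successive cones of self-maps of positive degree.
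\end{proposition}

\begin{proof}
By Theorem \ref{free},
\[
H^*(\Sym S)=\F[z_1,\dots,z_c]\otimes K ,
\]
where the $z_i$ are even and positive. The algebra $K$ is generated by non-positive classes and finitely many exterior classes, so it is bounded. Let $l_i$ be the length of $z_i$ and $\lambda_il_i$ its excess. We order the $z_i$ so that $\lambda_1\ge\dots\ge\lambda_c>0$.

We work with modules filtered by length as well as by weight, and write $\gr^{\rm len}$ for the associated graded with respect to length. Starting from $M^0=R'\otimes_RM$, we construct finite modules $M^i$ of this kind with
\[
\gr^{\rm len}M^i\simeq M\otimes\bigl(\Sym(S)/(z_1^{a_1},\dots,z_i^{a_i})\bigr),
\]
where the quotient denotes the iterated cone. Since the $z_j^{a_j}$ form a regular sequence, the cohomology of this cone is the corresponding quotient of $H^*(\Sym S)$.

Suppose that $M^{i-1}$ has been constructed. The nonzero classes of length $l$ in $\gr^{\rm len}M^{i-1}$ have excess at most $\lambda_il$ plus a constant. The associative algebra $\mathcal E=\End_{R'}(M^{i-1})$ is a finite iterated extension of shifts of $M^{i-1}$. So its length filtration is bounded below, and there is a constant $\kappa$ such that
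\begin{equation}\label{line}
\text{every nonzero class of length $l$ in $\gr^{\rm len}\mathcal E$ has excess}\ \le\lambda_il+\kappa .
\end{equation}

Consider the multiplicative spectral sequence of the length filtration of $\mathcal E$, in all weights at once. The differential $d_h$ raises the degree by one, preserves the weight and lowers the length by $h$. The class $z_i$ is even and central on the first page, since it comes from $\gr^{\rm len}R'$. By the Leibniz rule, $z_i^{p^b}$ survives $d_1,\dots,d_b$.

For any $a$, the class $d_h(z_i^a)$ has length $al_i-h$ and excess $a\lambda_il_i+1$. By \eqref{line} it vanishes as soon as $\lambda_ih\ge\kappa$, a condition which does not involve $a$. Hence $z_i^{a_i}$ is a permanent cycle for $a_i=p^b$ with $b$ large.

As the filtration is bounded below, $z_i^{a_i}$ lifts to a class of $\mathcal E$ in the same length. This class is a self-map of $M^{i-1}$ which induces multiplication by $z_i^{a_i}$ on $\gr^{\rm len}$. Its degree is positive, because its weight and its excess are. We let $M^i$ be its cone.

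Finally $\gr^{\rm len}M^c$ is bounded, uniformly in the length. The length filtration is exhaustive and bounded below, so $M^c$ is bounded.
\end{proof}

\begin{lemma}\label{thick}
Let $R$ be as in Theorem \ref{model}, and let $M$ be a finite bounded $R$-module. Then $\widehat M$ lies in the thick subcategory of $B$-modules generated by $A$.
\end{lemma}

\begin{proof}
All tensor products in this proof are over $R$. Let $L\to R$ be the fibre of $R\to N$. By Theorem \ref{model}(i), $L^{\otimes a}$ is a finite iterated extension of modules $R\langle i,w\rangle$ with $i-w>a$. The module $\End_R(M)$ is bounded, being a finite iterated extension of shifts of $M$. So for large $a$ every map $L^{\otimes a}\to\End_R(M)$ is null.

In particular $L^{\otimes a}\otimes M\to M$ is null, and $M$ is a retract of $M\otimes(R/L^{\otimes a})$. The latter is an iterated extension of the modules $M\otimes L^{\otimes b}\otimes N$ with $0\le b<a$, hence of finitely many shifts of $N$. It remains to apply realization and Theorem \ref{model}(ii).
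\end{proof}

\begin{theorem}\label{main}
Let $p$ be an odd prime and $G=(\Z/p)^r$. Let $X$ be a finite-dimensional $G$-CW complex whose mod $p$ cohomology ring is that of a product of $k\ge1$ spheres of positive dimensions. Then some isotropy group has corank in $G$ at most $2k^3$ if $p\ge5$, and at most $2k^4$ if $p=3$. In particular, if the action is free, then
\[
r\le2k^3\quad(p\ge5),\qquad\qquad r\le2k^4\quad(p=3).
\]
\end{theorem}

\begin{proof}
Let $E\subset G$ be the kernel of the action on the indecomposables of $H^*(X;\F)$. The quotient $G/E$ is a $p$-subgroup of $GL_k(\F)$, so $\operatorname{rank}E\ge r-\binom k2$. Apply Theorem \ref{model} to $E$, and let $\nu$ be as in Corollary \ref{count}.

By \eqref{cells} and Theorem \ref{model}(iii), $R$ is obtained from $\F$ by attaching the finitely many cells $\mathcal Q(\gr R)_m$, each with finitely many positive classes. Start with the bounded module $\F$ and apply Proposition \ref{selfmaps} to each of these cells. We obtain a finite bounded $R$-module $M$ which arises from $R$ by $\nu$ successive cones of self-maps of positive degree. Then $\widehat M$ arises from $B$ in the same way.

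Say that a perfect $B$-module $J$ \emph{has growth $\le c$} if $\sum_{i\le n}\dim H^i(J)=O(n^c)$. Such modules form a thick subcategory. Let $\rho$ be the largest rank of an isotropy group of $E$. By Theorem \ref{quillen} the module $A$ has growth $\le\rho$, and by Lemma \ref{thick} so does $\widehat M$.

If $J'$ is the cone of a map $J[-d]\to J$ with $d>0$, then
\[
\dim H^i(J)\le\dim H^i(J')+\dim H^{i-d}(J).
\]
So if $J'$ has growth $\le c$, then $J$ has growth $\le c+1$. It follows that $B$ has growth $\le\rho+\nu$, that is, $\operatorname{rank}E\le\rho+\nu$. By Corollary \ref{count},
\[
r-\rho\le\nu+\binom k2\le2k^{s+1}. \qedhere
\]
\end{proof}

\begin{corollary}
If a finite group acts freely on a finite complex homotopy equivalent to a product of $k$ spheres of positive dimensions, then each of its abelian subgroups is generated by at most $2k^4$ elements.
\end{corollary}

\begin{proof}
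The minimal number of generators of a finite abelian group is the largest rank of an elementary abelian subgroup. Use Theorem \ref{main} at odd primes. At the prime $2$, use VandeBogert's theorem (\cite{Va}) that a nonempty finite free $(\Z/2)^r$-complex has total mod $2$ Betti number at least $2^r$.
\end{proof}

\begin{remark}
For a product of odd spheres and $p\ge5$, the constant terms $(y_j,\emptyset)$ account for at most $k$ cones, which is the number predicted by Conjecture \ref{conj}. All the other cones come from the linear and quadratic coefficients. In the rational argument these terms can be ignored, because odd classes are nilpotent. We do not know how to ignore them at an arbitrary odd prime, and this is what separates Theorem \ref{main} from the conjecture for homologically trivial actions on such products.
\end{remark}

\end{document}
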